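\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}
\usepackage{enumitem}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}
\allowdisplaybreaks

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{proposition}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{claim}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OT}{\mathrm{OPT}_{\mathcal T}}
\newcommand{\E}{\mathbb E}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\eps}{\varepsilon}

\title{Caching with Restricted Slots on Every Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a shared cache, a request is often allowed to use only some of the slots. The \emph{heterogeneous $k$-server} problem is the general form of this constraint: a request names a point of a metric space together with the set of servers that may serve it. It contains public-private caching, restricted caching, their weighted versions, and the $k$-server problem. On general metrics, no competitive ratio depending only on $k$ has appeared in the literature for $k\ge3$.

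We determine the randomized competitive ratio up to polylogarithmic factors. On every metric space with at least two points, it lies between $\Omega(k)$ and $O(k\log^4k)$. The algorithm embeds each server into its own evolving tree, maintains a fractional solution that may have negative entries, and rounds it online without loss. For deterministic algorithms, we show that the worst-case ratio is $k^{\Theta(k)}$. The lower bound holds on the line and on weighted stars, and it exceeds the known upper bound of $k2^k$ for uniform metrics.
\end{abstract}

\section{Introduction}

Classical caching treats all cache slots as interchangeable, but caches shared between users or processors rarely work this way. Ibrahimpur, Purohit, Svitkina, Vee and Wang~\cite{reserves} introduced \emph{public-private caching}, in which a user's page may be stored in that user's private slots or in a public pool. They showed that the identities of the slots can be forgotten at a loss of a factor two, and obtained an $O(\log k)$-competitive algorithm, which was later made efficient~\cite{marking}. Their reduction uses three features of the model: each page has one owner, there is a single shared pool, and all pages cost the same. Once these assumptions are dropped, one has to ask how much slot identities cost in general.

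Chrobak et al.~\cite{hetero} formalized this question as the \emph{heterogeneous $k$-server} problem. There are $k$ servers in a metric space, and a request $(p,S)$ must be served by bringing a server from the set $S$ to the point $p$. Servers play the role of slots, and points the role of pages. On uniform metrics, the deterministic ratio lies between $\Omega(2^k/\sqrt k)$ and $k2^k$, and the randomized ratio is $\Omega(k)$ and $O(k^2\log k)$~\cite{hetero,BEKN,BJS}. The upper bounds come from the generalized $k$-server problem on uniform metrics, for which Hwang~\cite{Hwang} recently gave tight randomized bounds. Beyond uniform metrics, results are known for special families of sets $S$, such as a deterministic $O(k)$ ratio on weighted stars when each $S$ is a singleton or contains all servers~\cite{hetero}; see also~\cite{pref}.

Chrobak et al.\ left arbitrary metrics open. Competitive algorithms are known for $k=2$~\cite{SS}, and the theory of metrical task systems gives a ratio of $O(k^2\log^2|M|)$ on a finite space $M$~\cite{BCLL}. The recent optimal bounds for the $k$-server problem~\cite{CKZ,OAI} concern interchangeable servers. Servers that are not interchangeable can be much harder to manage: if they differ in movement cost, even randomized algorithms on uniform metrics have exponential ratio~\cite{AC}.

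\subsection{Our Contributions and Techniques}

Our main result, Theorem~\ref{thm:main}, is that arbitrary restrictions on who may serve a request can be handled with a nearly linear ratio on every metric space. We begin with lower bounds (Appendix~\ref{apx:lower}). The first adapts the forcing sequences that Chrobak et al.~\cite{hetero} use for their $\Omega(k)$ bound on uniform metrics. The second shows that the metric does matter for deterministic algorithms.

\begin{restatable}{theorem}{lowerthm}\label{thm:lower}
On every metric space with at least two points, every randomized algorithm for heterogeneous $k$-server has competitive ratio $\Omega(k)$. On the line, and on a suitable weighted star, every deterministic algorithm has competitive ratio $k^{\Omega(k)}$.
\end{restatable}

Both of our algorithms simulate an ordinary $k$-server algorithm that ignores the sets $S$. We call its servers \emph{scouts}. Letting the real servers ride on the scouts already matches the deterministic lower bound up to the constant in the exponent (Section~\ref{sec:det}).

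\begin{restatable}{theorem}{detthm}\label{thm:det}
On every metric space, there is an $O(k^{k+2})$-competitive deterministic algorithm for heterogeneous $k$-server.
\end{restatable}

Riding is too expensive for a nearly linear bound, since one scout may carry all $k$ servers. Instead, we give each server its own evolving tree, built from the posterior distribution of that server's position in an optimal schedule (Section~\ref{sec:embed}). The scouts enter the construction only with a tiny weight. This reduces the problem to a \emph{tree game}, defined in Section~\ref{sec:prelims} along with its parameters $h$, $n$, $H$, $Z$ and its optimal cost $\OT$.

\begin{restatable}{proposition}{embedprop}\label{prop:embed}
Let the metric be finite, and let the request sequence be drawn from a known distribution of finite support. One can generate online a random instance of the tree game with $h=O(\log k)$, $n=O(k^2\log k)$, $H\le4\,\OPT$,
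\[
\E[\OT]\le O(\log^2k)\,\E[\OPT],\qquad\text{and}\qquad \E[Z]\le O(k^2\log^2k)\,\E[\OPT].
\]
Any solution of this instance yields online a solution of the original one of at most $8$ times the cost.
\end{restatable}

For the tree game, we apply a multi-scale soft minimum to the work function (Section~\ref{sec:frac}). The resulting distribution moves slowly, but puts a little mass on infeasible configurations. We cancel this mass by subtracting other slowly moving distributions, and allow the result to have negative entries.

\begin{restatable}{theorem}{fracthm}\label{thm:frac}
The tree game has an online signed fractional algorithm of cost
$O(kh\log(kn))\,\OT+O(kH+Z/k)$.
\end{restatable}

Finally, signed fractional solutions can be rounded online at no loss (Section~\ref{sec:round}).

\begin{restatable}{theorem}{mainthm}\label{thm:main}
On every metric space, there is an $O(k\log^4k)$-competitive randomized algorithm for heterogeneous $k$-server.
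\end{restatable}

These are information-theoretic results: we make no claim about running time, and Theorem~\ref{thm:main} uses minimax and compactness. We also claim no improvement for uniform metrics.

Several ingredients have earlier sources. The nested soft minimum is dual to the multi-scale entropies of~\cite{BCLL,CL}, where movement is also counted in one direction only. Dynamic tree embeddings, and the rounding of slightly infeasible fractional solutions, appear in~\cite{BCLLM}. Claim~\ref{claim:cells} is Bartal's ball carving~\cite{Bartal}, restarted periodically. Passing to a known distribution is Yao's principle~\cite{Yao}. To our recollection, \cite{OAI} also builds partitions from the posterior of an optimal schedule; we use no statement from that paper.

\section{Preliminaries and Notation}\label{sec:prelims}

Let $(M,d)$ be a metric space and $k\ge2$. A \emph{configuration} is a tuple $x\in M^k$, and $d(x,y)=\sum_id(x_i,y_i)$. We write $x[i\to p]$ for $x$ with coordinate $i$ replaced by $p$. A request $\sigma_t=(p_t,S_t)$, with $\emptyset\ne S_t\subseteq[k]$, is served by $x$ if $x_i=p_t$ for some $i\in S_t$. The cost of a schedule is its total movement. An algorithm is \emph{$\rho$-competitive} if $\E[\ALG]\le\rho\,\OPT+b$ on every fixed sequence, where $b$ does not depend on the sequence.

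At the price of an additive constant, we assume that all servers start at one point $p_0$. Every requested point is then within distance $\OPT$ of $p_0$. By the triangle inequality, every online or offline algorithm can be made \emph{lazy}: it moves only when the current request is unserved, and then moves one server directly to $p_t$.

The \emph{work function} $w_t(x)$ is the least cost of serving the first $t$ requests and ending at $x$. It is $1$-Lipschitz in $x$ and nondecreasing in $t$. If $x$ does not serve $\sigma_t$, then
\begin{equation}\label{eq:wf}
w_t(x)=w_t(x[i\to p_t])+d(x_i,p_t)\qquad\text{for some }i\in S_t.
\end{equation}
Indeed, an optimal schedule ending at $x$ serves $\sigma_t$ with some $i\in S_t$, and it can move that server last.

The work function algorithm for ordinary $k$-server is $(4k-2)$-competitive with no additive constant~\cite{KP,EFKR}.\footnote{To allow coincident starting positions, split $p_0$ into $k$ points at a tiny mutual distance. The extra error is absorbed in~\eqref{eq:scouts} when $M$ is finite, and the compactness argument of Lemma~\ref{lem:yao} then covers all $M$.} We run a lazy version of it on $p_1,p_2,\dots$ and call its servers $v_1(t),\dots,v_k(t)$ the \emph{scouts}. Let $V_t$ be their movement at step $t$, and $V=\sum_tV_t$. Then
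\begin{equation}\label{eq:scouts}
p_t\in\{v_1(t),\dots,v_k(t)\}\qquad\text{and}\qquad V\le4k\,\OPT.
\end{equation}

\begin{lemma}\label{lem:yao}
Suppose that for every finite metric and every finitely supported distribution on request sequences, some online algorithm has $\E[\ALG]\le\rho\,\E[\OPT]$. Then every metric space has a $\rho$-competitive randomized algorithm.
\end{lemma}

\begin{proof}
Consider a finite set of sequences. It involves finitely many points, and there are finitely many ways for a lazy deterministic algorithm to behave on it. By the minimax theorem, some mixture of these has $\E[\ALG]\le\rho\,\OPT$ on each sequence of the set.

A lazy deterministic algorithm is a map that assigns a permitted server to each nonempty finite request sequence. These maps form a compact product space, on which the cost of any fixed sequence is continuous. The Radon probability measures on this space are weak$^*$ compact. Each sequence imposes a closed constraint on them, and any finitely many constraints can be satisfied. Hence all can be satisfied at once.
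\end{proof}

\paragraph{The tree game.}
An \emph{address} is a string $z=(z_j)$ indexed by a fixed finite interval of integers. Its digits come from an alphabet with a special symbol $0$, and at most $h$ of them are nonzero. For $z\ne z'$, let $D(z,z')=2^j$, where $j$ is the largest index at which they differ. Thus addresses are the leaves of a tree, and $D$ is an ultrametric.

Server $i$ must always occupy an address in its \emph{active set} $A_i$, which has size at most $n$. It moves between active addresses at cost $D$. The set $A_i$ carries $k$ \emph{markers} $r_{i,1},\dots,r_{i,k}$, which may coincide. Initially each $A_i$ contains only the all-zero address. Events of four kinds arrive online:
\begin{itemize}[noitemsep]
\item an address is \emph{inserted} into some $A_i$;
\item an address without a marker is \emph{deleted} from some $A_i$, and server $i$ must first leave it;
\item a marker moves to another active address;
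\item a \emph{request} $(a,S)$ demands that some server $i\in S$ be at $r_{i,a}$.
\end{itemize}
The \emph{churn} $Z$ is the total movement of the markers plus, for each insertion and deletion, the distance from that address to the rest of $A_i$. The \emph{height} $H$ is the largest $2^j$ such that some address that is ever active has $z_j\ne0$, or $0$ if there is none. The optimal offline cost is $\OT$.

Let $X=\prod_iA_i$, with $D$ summed over the coordinates. For a signed measure $\alpha$ of total mass zero, $\|\alpha\|$ is the least cost of transporting its negative part $\alpha^-$ to its positive part $\alpha^+$. This is a norm. A \emph{signed fractional algorithm} starts at the initial point mass, and after each event outputs a signed measure $y$ on $X$ of total mass $1$. After a request, it must have $y(x)\le0$ for every $x$ that does not serve it. A change from $y$ to $y'$ costs $\|y'-y\|$.

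\section{Deterministic Algorithm}\label{sec:det}

\detthm*

\begin{proof}
For a map $f:[k]\to[k]$, let $x^f(t)$ be the configuration in which server $i$ is at $v_{f(i)}(t)$. Define
\[
u_t(f)=w_t(x^f(t))+k(V_1+\dots+V_t).
\]
Since $x^f$ moves by at most $kV_t$ at step $t$, the value $u_t(f)$ is nondecreasing in $t$, starting from $0$. At step $t$, the algorithm moves to $x^{f_t}(t)$, where $f_t$ minimizes
\[
u_t(f)+\tfrac12\,d\bigl(x^f(t),x^{f_{t-1}}(t)\bigr).
\]
This configuration serves the request. Otherwise, by~\eqref{eq:wf} and~\eqref{eq:scouts}, reassigning one server to a scout at $p_t$ would strictly decrease the objective.

Comparing $f_t$ with $f_{t-1}$ shows that step $t$ costs at most $kV_t+2(u_t(f_{t-1})-u_t(f_t))$. Summing over the $T$ steps,
\[
\ALG\le kV+2\sum_t\bigl(u_t(f_{t-1})-u_{t-1}(f_{t-1})\bigr)\le kV+2\sum_fu_T(f).
\]
All scouts and all servers of a lazy optimum are within $\OPT$ of $p_0$. Hence $u_T(f)\le(2k+1)\OPT+kV=O(k^2)\,\OPT$ for each of the $k^k$ maps.
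\end{proof}

\section{Reduction to the Tree Game}\label{sec:embed}

We now prove the reduction, restated here.

\embedprop*

\subsection{Notation}

Set $\eps=1/(4k^2)$, $\gamma=1/40$ and $\theta=\gamma/8$. By repeating last requests, we may assume that all sequences $\sigma$ in the support have the same length. Fix a lazy optimal schedule for each. We build the $k$ active sets separately, so fix a server $i$ and let $o(t)$ be its position in the optimal schedule.

We track $k+1$ \emph{particles}: the hidden point $o$ with weight $1$, and each scout with weight $\eps$. Their total weight is at most $2$. Let $\Lambda_i$ be their expected weighted movement. By~\eqref{eq:scouts},
\begin{equation}\label{eq:lambda}
\sum_i\Lambda_i=\E[\OPT]+k\eps\,\E[V]\le2\,\E[\OPT].
\end{equation}
The algorithm does not see $o(t)$, but at time $t$ it knows the \emph{weight} of each point $x\in M$:
\[
\wt(x)=\Pr[o(t)=x\mid\sigma_1,\dots,\sigma_t]+\eps\,|\{a:v_a(t)=x\}|.
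\]
Only $p_0,\dots,p_t$ can have positive weight. All coins of the algorithm are independent of $\sigma$.

\begin{claim}\label{claim:cells}
For each integer $j$, one can maintain online a random family of disjoint subsets of $M$, called \emph{cells}, such that the following hold for every fixed $\sigma$ and $t$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item Each cell has diameter at most $\theta2^j$, and each scout lies in a cell.
\item Cells may be added but are never modified. With probability at most $\eps V_t/2^j$, all old cells are discarded at step $t$; otherwise none is.
\item For any $x,y\in M$, the probability that some cell contains exactly one of them is at most $O(\log k)\,d(x,y)/2^j$.
\end{enumerate}
\end{claim}

\begin{proof}
Take a uniformly shifted grid of spacing $2^j/\eps$. When $V_1+\dots+V_t$ enters a new grid interval, start a new epoch and discard all cells. Let $R=\theta2^j/4$. Whenever a scout is farther than $R$ from all \emph{seeds} of the current epoch, its position becomes a seed. An epoch has at most $N_0=k+4/(\theta\eps)=O(k^2)$ seeds.

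Each seed draws an independent radius $s\in[R,2R]$ with density proportional to $e^{-\lambda s/R}$, where $\lambda=\ln(N_0+1)$. Its cell consists of the points of its ball that lie in no earlier cell. This gives (a) and (b).

For (c), fix the shift, and hence the seeds. The density at $s$ equals $(\lambda/R)(\Pr[\text{radius}\ge s]+1/N_0)$. If a ball contains at least one of $x,y$ with probability $q$, it therefore contains exactly one with probability at most $(\lambda d(x,y)/R)(q+1/N_0)$. Only the first ball containing one of the two points can separate them. Summing over the seeds bounds the probability of separation by $2\lambda d(x,y)/R$.
\end{proof}

For each depth $\ell\ge1$, take independent copies $Q_{\ell,j}$ of these families and an independent uniform offset $\beta_\ell\in[0,1)$. We call these the \emph{coins of depth $\ell$}. Every cell gets a unique nonzero name. Since $M$ is finite, only finitely many $j$ are needed.

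\subsection{Algorithm}

We maintain a rooted tree in which each node $u$ has a \emph{center} $c_u\in M$. Initially there is only the root, at depth $0$, with center $p_0$.

Each point $x$ follows a \emph{route} down from the root. Suppose it reaches a node $u$ of depth $\ell-1$. If $x\ne c_u$, its \emph{scale} at $u$ is $j=\lfloor\log_2d(x,c_u)+\beta_\ell\rfloor$, so that
\begin{equation}\label{eq:scale}
2^{j-1}<d(x,c_u)<2^{j+1}.
\end{equation}
If, moreover, $x$ lies in a cell $B$ of $Q_{\ell,j}$, then $(j,B)$ is its \emph{branch} at $u$. The children of $u$ are labeled by distinct branches. The route continues to the child labeled by the branch of $x$ if there is one, and otherwise stops at $u$. The weight of a node or a branch is the total weight of the points whose routes use it. We write $(j(v),B(v))$ for the label of a non-root node $v$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{Updating the tree of server $i$ at time $t$.}\label{alg:tree}
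\textbf{Step 1.} Update all $Q_{\ell,j}$. Delete each node whose cell was discarded.\;
\textbf{Step 2.} Advance the particles and the weights to time $t$.\;
\ForEach{node $u$, in order of depth, including newly created nodes}{
\textbf{Step 3.} Among $c_u$ and the points of positive weight routed through $u$, choose $c$ minimizing
$\sum_{x\text{ routed through }u}\wt(x)\,d(x,c)+\frac14\wt(u)\,d(c_u,c)$.\;
\If{$\eta:=d(c_u,c)>0$}{delete each child $v$ of $u$ with $2^{j(v)}\le\eta$, and set $c_u\leftarrow c$.}
\textbf{Step 4.} Delete each child of $u$ of weight less than $\eps/16$.\;
\textbf{Step 5.} For each branch at $u$ of weight at least $\eps$ that has no child, create one, centered at a point of positive weight in that branch.\;
}
\end{algorithm}

Deleting a node in Algorithm~\ref{alg:tree} deletes its whole subtree, from the leaves upward. A center $c_u$ is always chosen among points routed through $u$. It therefore lies in the cell of every non-root node on the path from the root to $u$, including $u$ itself. By~\eqref{eq:scale}, scales strictly decrease along every such path.

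The \emph{address} of $u$ has the name of $B(v)$ at index $j(v)$ for each non-root $v$ on this path, and zeros elsewhere. The set $A_i$ consists of the addresses of all nodes, and the address of $u$ \emph{represents} the point $c_u$. An address must represent the same point for as long as it is active. We therefore implement a center move of length $\eta$, after deleting the small children, by four events:
\begin{enumerate}[noitemsep]
\item Insert a temporary address representing the old center. It is the address of $u$ with a fresh digit at the index $j$ for which $\eta<2^j\le2\eta$.
\item Delete the address of $u$.
\item Insert the address of $u$ again, now representing the new center.
\item Delete the temporary address.
\end{enumerate}

Each particle has a \emph{token}, kept at the address of the last node on its route. A token leaves a subtree just before the subtree is deleted. During a center move, tokens at $u$ wait at the temporary address. The token of scout $a$ is the marker $r_{i,a}$. The token of $o$ is used only in the analysis.

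After updating all $k$ trees, we choose $a$ with $v_a(t)=p_t$ and issue the request $(a,S_t)$.

\subsection{Analysis}

\begin{claim}\label{claim:structure}
(a) The tree has depth $O(\log k)$ and $O(k^2\log k)$ nodes. (b) After an update, the route of each scout ends at a node centered at that scout. (c) Two simultaneously active addresses $z,z'$ represent points at distance at most $8D(z,z')$.
\end{claim}

\begin{proof}
(a) By the triangle inequality, after Step 3 no candidate $c'$ improves $\sum_x\wt(x)d(x,c_u)$ by more than $\frac14\wt(u)d(c_u,c')$. Suppose a branch at $u$ had weight greater than $\frac34\wt(u)$. Take $c'$ of positive weight in it, and let $b=d(c_u,c')>0$. By~\eqref{eq:scale}, all points of the branch are within $2\theta b$ of $c'$. Moving the center to $c'$ would gain at least
\[
\bigl(\tfrac34(1-4\theta)-\tfrac14\bigr)\wt(u)\,b>\tfrac14\wt(u)\,b,
\]
a contradiction. So after an update, a node of depth $\ell$ has weight between $\eps/16$ and $2(3/4)^\ell$. This bounds the depth, and each depth has at most $32/\eps$ nodes. Every node present during an update is also present before or after it.

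(b) A scout has weight at least $\eps$ and lies in a cell of every $Q_{\ell,j}$. At any node not centered at the scout, Step 5 ensures that its branch has a child.

(c) Let $v$ be a child of $u$. When $v$ is created or survives Step 4, some point is routed through it. By~\eqref{eq:scale}, all of $B(v)$ is then within $3\cdot2^{j(v)}$ of $c_u$. Before the next Step 4, the center $c_u$ moves at most once, and by less than $2^{j(v)}$ if $v$ survives. Hence all centers in the subtree of $v$ are always within $4\cdot2^{j(v)}$ of $c_u$. The same holds for a temporary address, viewed as a child of $u$. Now let $u$ be the lowest common ancestor of $z$ and $z'$. The children of $u$ leading to them have $2^{j(v)}\le D(z,z')$, so both points are within $4D(z,z')$ of $c_u$.
\end{proof}

Define the total amount of restructuring by
\[
G=\E\Bigl[\sum_{\text{center moves}}\wt(u)\,\eta+\sum_{\text{created nodes }v}\wt(v)\,2^{j(v)}\Bigr],
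\]
with each weight taken at the time of the operation.

\begin{lemma}\label{lem:tokens}
Both $G$ and the expected weighted movement of the tokens are $O(\log^2k)\,\Lambda_i$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:embed}, given Lemma~\ref{lem:tokens}]
Keep each real server at the point represented by its address. By Claim~\ref{claim:structure}(b) and (c), this serves all requests at no more than $8$ times the tree cost. Part (a) gives the bounds on $h$ and $n$. All centers are within $\OPT$ of $p_0$, so $H\le4\,\OPT$.

If the optimal schedule serves $\sigma_t$ with server $i$, then $o(t)=v_a(t)$, and the token of $o$ is at $r_{i,a}$. The $k$ hidden tokens therefore form a feasible offline solution. The bound on $\E[\OT]$ follows from Lemma~\ref{lem:tokens} and~\eqref{eq:lambda}.

A node $v$ is created with weight at least $\eps$, and its creation and deletion add at most $2\cdot2^{j(v)}$ to the churn. A center move occurs at a node of weight at least $\eps/16$, and its four events add at most $8\eta$. Markers have weight $\eps$. Hence $\E[Z]\le O(\log^2k)\sum_i\Lambda_i/\eps$, as required.
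\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tokens}]
For a point $x$ routed through $u$, define
\[
\tail_u(x)=\begin{cases}\gamma\,d(x,c_u)&\text{if the route stops at }u,\\ d(x,c_v)+\tail_v(x)&\text{if it continues to }v.\end{cases}
\]
In the second case, $d(x,c_v)\le\theta2^{j(v)}\le\frac\gamma4d(x,c_u)$. By induction from the leaves,
\begin{equation}\label{eq:tail}
0\le\tail_u(x)\le\gamma\,d(x,c_u),\quad\text{and}\quad\tail_u(x)\le\tfrac\gamma2d(x,c_u)\text{ if the route continues.}
\end{equation}
The potential of $x$ is $d(x,c_{\mathrm{root}})+\tail_{\mathrm{root}}(x)$. Let $\Phi$ be the expected weighted sum of the potentials of the particles. It is nonnegative and initially zero.

We use one independence property throughout. The nodes of depth less than $\ell$, their centers, and the points routed through them are determined by $\sigma$ and the coins of depth less than $\ell$.

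\paragraph*{Step 1 (Cells are discarded):}
New cells do not change any route. Fix a particle and a depth $\ell$. Condition on $\sigma$, on the coins of smaller depth, and on $\beta_\ell$. This fixes the particle's scale $j$ at its node of depth $\ell-1$. The cells of $Q_{\ell,j}$ are discarded with probability at most $\eps V_t/2^j$. If the route is cut there, the potential rises and the token moves by $O(2^j)$. Summing over depths, particles and times, both totals are $O(\log k)\,\eps\,\E[V]\le O(\log k)\Lambda_i$.

\paragraph*{Step 2 (Particles move):}
Suppose a particle moves from $x$ to $y$, and let $\eta=d(x,y)$. The common part of the two routes changes the potential by $O(\eta\log k)$. If the routes part at $u$, let $b=\max\{d(x,c_u),d(y,c_u)\}$. By~\eqref{eq:scale} and~\eqref{eq:tail}, the additional rise in potential and the movement of the token are $O(b)$.

Condition on $\sigma$ and the coins of depth less than $\ell$, and suppose both routes reach a node $u$ of depth $\ell-1$. If $b\le2\eta$, parting costs $O(\eta)$. Otherwise, the two scales differ with probability $O(\eta/b)$ over $\beta_\ell$. If both equal $j$, then $2^j>b/2$, and the routes part only if a cell separates $x$ from $y$. By Claim~\ref{claim:cells}(c), this has probability $O(\log k)\,\eta/b$. Summing over depths, the expected rise and the expected token movement are $O(\log^2k)\,\eta$. Their weighted totals are $O(\log^2k)\Lambda_i$.

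\medskip
In the remaining steps, condition on $\sigma_1,\dots,\sigma_t$. The hidden point is then independent of the coins, so the expected particle weight at $x$ is $\wt(x)$.

\paragraph*{Step 3 (A center moves):}
Let $u$ have depth $\ell-1$, and also condition on the coins of depth less than $\ell$. This fixes the move and its length $\eta$. By the choice of $c$, the sum $\sum_x\wt(x)d(x,c_u)$ falls by at least $\frac14\wt(u)\eta$. Consider a point $x$ routed through $u$, at distance $b$ from the old center.
\begin{itemize}[noitemsep]
\item If $b\le4\eta$, then $\tail_u(x)$ rises by at most $5\gamma\eta$, and a token of a particle at $x$ moves by $O(\eta)$.
\item If $b>4\eta$, the child used by $x$, if any, is not deleted. The scale of $x$ changes with probability at most $2\eta/b$ over $\beta_\ell$. In that event, the tail rises by at most $\frac54\gamma b$ and the token moves by $O(b)$. Otherwise the route is unchanged, the tail rises by at most $\gamma\eta$, and the token moves by $O(\eta)$.
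\end{itemize}
In both cases, the expected rise of the tail is at most $5\gamma\eta=\eta/8$. Thus the move lowers the potential by at least $\frac18\wt(u)\eta$ in expectation, and it costs the tokens $O(\wt(u)\eta)$.

\paragraph*{Steps 4 and 5 (Children are deleted and created):}
By~\eqref{eq:scale} and~\eqref{eq:tail}, creating $v$ lowers the potential by at least $\frac\gamma4\wt(v)2^{j(v)}$, where $\wt(v)\ge\eps$. Deleting $v$ in Step 4 raises it by at most $2\gamma2^{j(v)}\eps/16$, which is at most half of the earlier drop. The weighted token movement of both operations is bounded by a constant times the contribution of $v$ to $G$.

\medskip
Adding up, the final potential satisfies $0\le\Phi\le O(\log^2k)\Lambda_i-\frac\gamma8G$. This bounds $G$. The weighted token movement is $O(\log^2k)\Lambda_i+O(G)$.
\end{proof}

\section{Fractional Algorithm for the Tree Game}\label{sec:frac}

This section proves the following theorem.

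\fracthm*

\subsection{Notation}

After rescaling, the digits are indexed by $1,\dots,J$. We may assume $2\le h\le n$. Set
\[
L=40\ln(kn),\qquad\tau_j=2^j/L,\qquad\xi=2n^3e^{-L/2},\qquad\Gamma=4k^2nL.
\]
These choices ensure that
\begin{equation}\label{eq:small}
\xi\,\Gamma k^3n^2\le1.
\end{equation}

A \emph{block of level $j$} consists of the configurations in $X$ that have prescribed digits at all indices at least $j$, in every coordinate. We identify blocks at different times by these digits. Let $B_j(x)$ be the level-$j$ block containing $x$. Thus $B_1(x)=\{x\}$ and $B_{J+1}(x)=X$.

For $g:X\to\mathbb R$, define a nested soft minimum $F_g$ and a distribution $\mu_g$. Put $F_g(\{x\})=g(x)$. For a block $U$ of level $j+1$, with $B$ ranging over its sub-blocks of level $j$, put
\[
F_g(U)=-\tau_j\ln\sum_{B\subseteq U}e^{-F_g(B)/\tau_j},\qquad\mu_g(B\mid U)=e^{(F_g(U)-F_g(B))/\tau_j}.
\]
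We write $F(g)=F_g(X)$. The following facts follow by induction on the level.
\begin{itemize}[noitemsep]
\item $F_g(B)$ is concave and nondecreasing in $g$, and at most $\min_Bg$. Its derivative with respect to $g(x)$ is $\mu_g(x\mid B)$.
\item Adding a constant to $g$ adds it to $F_g$ and leaves $\mu_g$ unchanged.
\item If $g$ is a function of $x_i$ plus a function of the other coordinates, then $\mu_g$ is the product of the two corresponding distributions.
\item Removing configurations from $X$ is the limit of raising their values to $+\infty$.
\end{itemize}
Multiplying the conditional probabilities gives, for $j\le J$,
\begin{equation}\label{eq:logmu}
\ln\mu_g(B_j(x))=-\frac{F_g(B_j(x))}{\tau_j}+\sum_{l=j+1}^{J+1}\lambda_lF_g(B_l(x)),
\end{equation}
where $\lambda_l=1/\tau_{l-1}-1/\tau_l$ for $l\le J$, and $\lambda_{J+1}=1/\tau_J$. All $\lambda_l$ are positive.

For a block $B$ of level $j\le J$, let $\omega(B)$ be $2^j$ times the number of coordinates whose $j$th digit is nonzero. If $D(x_i,x'_i)=2^j$, then $x$ and $x'$ lie in different level-$j$ blocks, and one of the two $j$th digits is nonzero. Hence $D(x,x')$ is at most the total $\omega$-weight of the blocks containing exactly one of $x,x'$. The usual formula for transportation cost on a tree gives
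\[
\|\alpha\|\le N(\alpha):=\sum_B\omega(B)\,|\alpha(B)|.
\]

\subsection{Algorithm}

Let $w$ be the work function of the tree game on the current $X$. It is $1$-Lipschitz and changes as follows.
\begin{itemize}[noitemsep]
\item A request increases $w$, and the analogue of~\eqref{eq:wf} holds.
\item A deletion restricts $w$, and a marker move leaves it unchanged.
\item Inserting $z$ into $A_i$ keeps the old values. If $x_i=z$, then $w(x)=w(x[i\to r])+D(z,r)$ for some $r\in A_i\setminus\{z\}$.
\end{itemize}
For $r\in A_i$, define the $1$-Lipschitz function
\[
g_{i,r}(x)=w(x[i\to r])+\tfrac12D(x_i,r).
\]
After each event, the algorithm outputs
\begin{equation}\label{eq:y}
y=\frac1{1-k^2\xi}\Bigl(\mu_w-\xi\sum_{i=1}^k\sum_{a=1}^k\mu_{g_{i,r_{i,a}}}\Bigr).
\end{equation}
This signed measure has total mass $1$, and $k^2\xi\le\frac12$ by~\eqref{eq:small}.

\subsection{Analysis}

The first claim shows that the subtraction removes all mass from infeasible configurations.

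\begin{claim}\label{claim:dom}
If $r\in A_i$, $x_i\ne r$, and $w(x)=w(x[i\to r])+D(x_i,r)$, then $\mu_w(x)\le\xi\,\mu_{g_{i,r}}(x)$.
\end{claim}

\begin{proof}
Let $g(x')=w(x'[i\to r])+D(x'_i,r)$. Then $g\ge w$ everywhere, with equality at $x$. By~\eqref{eq:logmu} with $j=1$, we get $\mu_w(x)\le\mu_g(x)$.

Both $\mu_g$ and $\mu_{g_{i,r}}$ are product distributions, with the same factor outside coordinate $i$. Their factors in coordinate $i$ are $\rho_1$ and $\rho_{1/2}$, where $\rho_s$ is the distribution on $A_i$ defined by the function $sD(\cdot,r)$. It remains to show that $\rho_1(z)\le\xi\rho_{1/2}(z)$ for $z\ne r$.

Let $D(z,r)=2^j$, and let $B\subseteq U$ be the blocks of $A_i$ of levels $j$ and $j+1$ that contain $z$. The function is constant on $B$, so $\rho_s(z\mid B)$ does not depend on $s$. On a single coordinate, the soft minimum of a level-$j$ block is at most $\sum_{l<j}\tau_l\ln n\le\tau_j\ln n$ below its minimum. Since $r\in U$, the soft minimum of $B$ lies in $[s2^j-\tau_j\ln n,\,s2^j]$ and that of $U$ lies in $[-2\tau_j\ln n,\,0]$. Hence
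\[
n^{-2}e^{-sL}\le\rho_s(B\mid U)\le ne^{-sL}.
\]
Applying the upper bound to every $z\ne r$ gives $\rho_{1/2}(U)\ge\rho_{1/2}(r)\ge1-n^2e^{-L/2}\ge\frac12$. Therefore
\[
\frac{\rho_1(z)}{\rho_{1/2}(z)}=\frac{\rho_1(B)}{\rho_{1/2}(B)}\le\frac{ne^{-L}}{\frac12n^{-2}e^{-L/2}}=\xi.\qedhere
\]
\end{proof}

Next we bound movement by the growth of $F$. The sharp bound counts only decreases, and it is the source of the linear dependence on $k$.

\begin{claim}\label{claim:move}
Suppose $g'$ is obtained from $g$ by increasing values or removing configurations, and let $\Delta=F(g')-F(g)$. Then
\[
\sum_B\omega(B)\bigl(\mu_g(B)-\mu_{g'}(B)\bigr)^+\le khL\,\Delta\qquad\text{and}\qquad N(\mu_{g'}-\mu_g)\le\Gamma\Delta.
\]
\end{claim}

\begin{proof}
Increase $g$ continuously, and let a dot denote the derivative. For every block, $\mu(B)\dot F(B)=\sum_{x\in B}\mu(x)\dot g(x)\ge0$. In particular, $\dot F=\sum_x\mu(x)\dot g(x)$.

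By~\eqref{eq:logmu}, a block of level $j$ has $\dot\mu(B)\ge-\mu(B)\dot F(B)/\tau_j$. The weighted rate of decrease is thus at most
\[
\sum_x\mu(x)\dot g(x)\sum_j\frac{\omega(B_j(x))}{\tau_j}\le khL\,\dot F,
\]
because $x$ has at most $kh$ nonzero digits.

For the second bound, write $\dot\mu=\sum_j\alpha_j$, where
\[
\alpha_j(x)=\mu(x)\bigl(\dot F(B_{j+1}(x))-\dot F(B_j(x))\bigr)/\tau_j.
\]
The measure $\alpha_j$ has $\ell_1$-norm at most $2\dot F/\tau_j$, and it sums to zero on each block of level $j+1$. Hence $N(\alpha_j)\le2k2^j\cdot2\dot F/\tau_j=4kL\dot F$. Moreover, $\alpha_j=0$ unless some $A_i$ contains two addresses at distance $2^j$. This happens for at most $kn$ values of $j$. Integrating proves both bounds.
\end{proof}

Inserting an address lowers $F$, and we need to know by how much.

\begin{claim}\label{claim:insert}
Let $z\in A_i$ be at distance $2^j$ from $A_i\setminus\{z\}$. Removing the configurations with $x_i=z$ raises $F(g)$ by at most $3\cdot2^j$ for every $1$-Lipschitz $g$. If $z$ has just been inserted, it raises $F(w)$ by at most $3n\xi\,2^j$.
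\end{claim}

\begin{proof}
Add $s\ge0$ to the values of these configurations, and let $P_s$ be their total probability. The increase to be bounded is $\int_0^\infty P_s\,ds$. By concavity of $F$, the value $P_s$ is nonincreasing in $s$.

Let $r$ be an active address with $D(z,r)=2^j$. A level-$j$ block $B$ that contains a configuration with $x_i=z$ contains only such configurations. Replacing $z$ by $r$ maps $B$ into a sibling block $B'$, and distinct blocks $B$ give distinct $B'$. By the Lipschitz property and monotonicity, $F(B)\ge F(B')+s-2^j$. Summing over $B$ gives $P_s\le e^{-(s-2^j)/\tau_j}$. Splitting the integral at $s=2\cdot2^j$ bounds it by $2^j(2P_0+e^{-L})$. This proves the first assertion.

If $z$ has just been inserted, each $x$ with $x_i=z$ satisfies the hypothesis of Claim~\ref{claim:dom} for some $r$. Hence $P_0\le n\xi$ for $g=w$, which proves the second.
\end{proof}

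\begin{proof}[Proof of Theorem~\ref{thm:frac}]
Suppose $x$ does not serve the current request $(a,S)$. By~\eqref{eq:wf}, Claim~\ref{claim:dom} applies with $r=r_{i,a}$ for some $i\in S$. Thus $y(x)\le0$, and the algorithm is feasible.

\paragraph*{Movement of $\mu_w$:}
The value $F(w)$ starts at $0$ and ends at most at $\OT$. It falls only at insertions, by a total of $I\le3n\xi Z$. So it rises by at most $\OT+I$ in total. Apply the first bound of Claim~\ref{claim:move} to requests and deletions, and the second to insertions, viewed in reverse. The $\omega$-weighted decreases of $\mu_w$ total at most $khL(\OT+I)+\Gamma I$.

The weighted increases exceed the decreases by the final value of $\sum_B\omega(B)\mu_w(B)$, which is at most $2kH$. By~\eqref{eq:small}, the total movement of $\mu_w$ is at most
\[
2khL(\OT+I)+2\Gamma I+2kH=O(khL)\,\OT+O(kH+Z/k).
\]

\paragraph*{Movement of the subtracted terms:}
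Fix $i$ and $a$, and let $g=g_{i,r_{i,a}}$. Requests increase $g$, deletions restrict it, and insertions keep its old values. A move of the marker by $\eta$ changes each value by at most $2\eta$. We treat this as subtracting the constant $2\eta$, which does not affect $\mu_g$, followed by an increase.

By Claim~\ref{claim:insert}, $F(g)$ falls by at most $3Z$ in total. It starts at $0$ and ends at most at $\min g\le\OT+H$. The second bound of Claim~\ref{claim:move} shows that $\mu_g$ moves by at most $\Gamma(\OT+H+6Z)$.

There are $k^2$ such terms in~\eqref{eq:y}, each with coefficient at most $2\xi$. By~\eqref{eq:small}, together they contribute $O((\OT+H+Z)/k)$.
\end{proof}

\section{Rounding}\label{sec:round}

It remains to turn the signed solution into a randomized one.

\mainthm*

\begin{proof}
Let $y_0,y_1,\dots$ be the outputs of the algorithm of Theorem~\ref{thm:frac}. We maintain probability distributions $\nu_t\le y_t^+$, starting with $\nu_0=y_0$.

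Given $\nu_{t-1}$, the nonnegative measures $\nu_{t-1}+y_t^-$ and $y_t^+$ have the same total mass. Take an optimal transport plan from the first to the second. Its cost depends only on their difference, and equals $\|y_t-\nu_{t-1}\|$. Split the plan at each source into the part carrying $\nu_{t-1}$ and the part carrying $y_t^-$. The algorithm moves randomly according to the first part. Let $\nu_t$ be its new distribution and $c_t$ its expected cost.

By construction $\nu_t\le y_t^+$, so the new configuration is active and serves the current request, if there is one. The second part of the plan transports $y_t^-$ to $y_t^+-\nu_t$, so it costs at least $\|y_t-\nu_t\|$. Therefore
\[
c_t+\|y_t-\nu_t\|\le\|y_t-\nu_{t-1}\|\le\|y_{t-1}-\nu_{t-1}\|+\|y_t-y_{t-1}\|.
\]
Telescoping gives $\sum_tc_t\le\sum_t\|y_t-y_{t-1}\|$, so the rounding loses nothing.

Now run this algorithm on the instance produced by Proposition~\ref{prop:embed}. Since $h\log(kn)=O(\log^2k)$, the expected cost in the original metric is at most
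\[
O(k\log^2k)\,\E[\OT]+O(k)\,\E[H]+O(1/k)\,\E[Z]=O(k\log^4k)\,\E[\OPT].
\]
This holds for every finite metric and every finitely supported distribution. Lemma~\ref{lem:yao} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} N.~Ayyadevara and A.~Chiplunkar. The randomized competitive ratio of weighted $k$-server is at least exponential. ESA 2021.
\bibitem{BEKN} N.~Bansal, M.~Eli\'a\v{s}, G.~Koumoutsos, and J.~Nederlof. Competitive algorithms for generalized $k$-server in uniform metrics. arXiv:1707.04519.
\bibitem{Bartal} Y.~Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. FOCS 1996.
\bibitem{BJS} M.~Bienkowski, \L.~Je\.z, and P.~Schmidt. Slaying hydrae: Improved bounds for generalized $k$-server in uniform metrics. arXiv:1810.00580.
\bibitem{BCLL} S.~Bubeck, M.~B. Cohen, J.~R. Lee, and Y.~T. Lee. Metrical task systems on trees via mirror descent and unfair gluing. SODA 2019.
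\bibitem{BCLLM} S.~Bubeck, M.~B. Cohen, J.~R. Lee, Y.~T. Lee, and A.~Madry. $k$-server via multiscale entropic regularization. STOC 2018.
\bibitem{pref} J.~Castenow, B.~Feldkord, T.~Knollmann, M.~Malatyali, and F.~Meyer auf der Heide. The $k$-server with preferences problem. SPAA 2022.
\bibitem{hetero} M.~Chrobak, S.~Haney, M.~Liaee, D.~Panigrahi, R.~Rajaraman, R.~Sundaram, and N.~E. Young. Online paging with heterogeneous cache slots. STACS 2023; arXiv:2206.05579.
\bibitem{CKZ} C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski. The $k$-server conjecture is true. arXiv:2609.15979.
\bibitem{CL} C.~Coester and J.~R. Lee. Pure entropic regularization for metrical task systems. COLT 2019.
\bibitem{EFKR} Y.~Emek, P.~Fraigniaud, A.~Korman, and A.~Ros\'en. On the additive constant of the $k$-server work function algorithm. \emph{Information Processing Letters}, 2010.
\bibitem{Hwang} J.~Hwang. Tight bounds for randomized generalized $k$-server on uniform metrics. arXiv:2610.37192.
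\bibitem{reserves} S.~Ibrahimpur, M.~Purohit, Z.~Svitkina, E.~Vee, and J.~R. Wang. Caching with reserves. APPROX 2022.
\bibitem{marking} S.~Ibrahimpur, M.~Purohit, Z.~Svitkina, E.~Vee, and J.~R. Wang. Efficient caching with reserves via marking. ICALP 2023.
\bibitem{KP} E.~Koutsoupias and C.~H. Papadimitriou. On the $k$-server conjecture. \emph{Journal of the ACM}, 1995.
\bibitem{OAI} OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, September 2026.
\bibitem{SS} R.~Sitters and L.~Stougie. The generalized two-server problem. \emph{Journal of the ACM}, 2006.
\bibitem{Yao} A.~C. Yao. Probabilistic computations: Toward a unified measure of complexity. FOCS 1977.
\end{thebibliography}

\appendix

\section{Lower Bounds}\label{apx:lower}

\lowerthm*

Throughout, $k$ is sufficiently large and the online algorithm is lazy.

\begin{proof}[Proof of the randomized bound]
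Scale the metric so that two points $p,q$ are at distance $1$, and let $m=\lfloor k/40\rfloor$. There is a family $\mathcal F$ of $2^m$ subsets of $[k]$ with $|A\setminus A'|\ge k/10$ for all distinct $A,A'\in\mathcal F$. Indeed, by Hoeffding's inequality, uniformly random sets fail with probability at most $4^me^{-0.045k}<1$. Let $C_A$ be the configuration with the servers of $A$ at $p$ and all others at $q$.

\paragraph*{Forcing gadget.}
For nonempty $\mathcal G\subseteq\mathcal F$, request $(p,S)$ for every $S$ that meets all members of $\mathcal G$. Then request $(q,S)$ for every $S$ that meets all their complements. Each $C_A$ with $A\in\mathcal G$ serves the whole gadget.

Conversely, suppose one configuration serves the whole gadget. Its set of servers at $p$ contains some $A\in\mathcal G$, since otherwise the complement of that set would give an unserved request. Likewise, its set at $q$ contains $[k]\setminus A'$ for some $A'\in\mathcal G$. Then $A\subseteq A'$, so $A=A'$ and the configuration is $C_A$.

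\paragraph*{Putting it together.}
A phase has $m$ stages. Let $\mathcal G_0=\mathcal F$, and let $\mathcal G_s$ be a uniformly random half of $\mathcal G_{s-1}$. Stage $s$ repeats the gadget for $\mathcal G_s$ exactly $k$ times. Apart from an initial constant, the optimum pays at most $k$ per phase by moving to the last surviving configuration.

In stage $s$, a deterministic online algorithm either makes at least $k$ moves or visits some $C_A$ with $A\in\mathcal G_s$. In the latter case, with probability $\frac12$ the first such $A$ is not in $\mathcal G_{s+1}$. The algorithm then makes at least $k/10$ moves in the two stages together. So it makes at least $\lfloor m/2\rfloor k/20$ moves per phase in expectation. Every move costs $1$, except possibly the first move of each server. Repeating independent phases gives the lower bound $\Omega(m)=\Omega(k)$ by Yao's principle.
\end{proof}

\begin{proof}[Proof of the deterministic bound]
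Let $m=\lfloor\sqrt k/4\rfloor$ and $N=\lceil(k/256)^m\rceil$. For each $U\subseteq[k]$ with $|U|\ge k/2$, fix a family $\mathcal F(U)$ of $N$ subsets of $U$ of size $4m$, such that $|B\setminus B'|\ge m$ for distinct members. A greedy choice works: there are at least $(k^2/16)^m$ subsets of this size, and each choice excludes at most $16^mk^m$ of them.

A \emph{chain} is a sequence $(B_1,\dots,B_\ell)$ with $\ell\le m$ and $B_i\in\mathcal F([k]\setminus(B_1\cup\dots\cup B_{i-1}))$. This is well defined since $4m^2\le k/2$. There are $N^m=k^{\Omega(k)}$ \emph{full} chains, meaning those of length $m$.

Let $\delta_1=1$ and $\delta_{i+1}=\delta_i/(4kmN^m)$. Take points $q_1,\dots,q_{m+1}$ with $\delta_i/2\le d(q_i,q_j)\le2\delta_i$ for all $i<j$. Such points exist on the line and on a weighted star. All servers start at $q_{m+1}$.

\paragraph*{The adversary.}
The adversary maintains a chain $(B_1,\dots,B_\ell)$ such that the algorithm has all of $B_i$ at $q_i$ for each $i$. If a server of $B_i$ moves, the adversary truncates the chain by removing $B_i,\dots,B_\ell$. Before each request, it extends the chain as far as possible.

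If $\ell<m$, it requests $q_{\ell+1}$ and permits every server that the algorithm does not have there. If $\ell=m$, it requests $(q_{m+1},B_1\cup\dots\cup B_m)$. Every request forces a move, so $\ALG$ grows without bound.

\paragraph*{Offline solutions.}
For each full chain $(B'_1,\dots,B'_m)$, we define an offline solution. Let $s$ be the first index with $B'_s\ne B_s$, and put $s=\ell+1$ if there is none. The solution keeps $B'_i$ at $q_i$ for $i\le\min(s,m)$. If $s\le\ell$, it also keeps one server of $B_s\setminus B'_s$ at each of $q_{s+1},\dots,q_{m+1}$. All other servers are at $q_{m+1}$.

If $s\le\ell$, this configuration serves the request, because all servers of $B_s$ are permitted. If $s=\ell+1\le m$, it also serves the request: the chain could not be extended, so some server of $B'_s$ is permitted. The only other case is $s=m+1$, in which the two full chains coincide. That one solution serves the request by a round trip of cost at most $4\delta_m$, while the algorithm pays at least $\delta_m/2$. Averaged over the $N^m$ solutions, these trips cost at most $8\,\ALG/N^m$.

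An extension or truncation at index $i$ makes each solution rearrange servers only among $q_{i+1},\dots,q_{m+1}$, at cost at most $2k\delta_{i+1}$. A truncation at index $i$ costs the algorithm at least $\delta_i/2$. Together with the at most $m$ extensions that it undoes, it costs each solution at most $2k(m+1)\delta_{i+1}\le\delta_i/N^m$. The initial placement and the extensions that are never undone contribute a constant $b$ that does not depend on the length of the sequence. Hence $\OPT\le10\,\ALG/N^m+b$, and the competitive ratio is at least $N^m/10=k^{\Omega(k)}$.
\end{proof}

\end{document}
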